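\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\af}{\mathfrak a}
\newcommand{\df}{\mathfrak d}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\fg}{\mathrm{fib.gen}}
\newcommand{\fgon}{\mathrm{fib.gon}}
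\newcommand{\covgon}{\mathrm{cov.gon}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}

\title{Exponential irrationality of Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koll\'ar's degeneration to characteristic $p$ has led to lower bounds of order $\sqrt n$ for the degree of irrationality and the fibering genus of some Fano $n$-folds. We show that these invariants, and also the fibering gonality, can grow exponentially with $n$. The reason is that they are multiplicative on very general complete intersections, even in the Fano range. For instance, the degree of irrationality is at least $\prod\lfloor (d_i-1)/2\rfloor$ once the dimension exceeds a constant times $\sum\log d_i$. For Kummer covers of projective space our bound is an equality, so every positive integer is the degree of irrationality of a Fano manifold of Picard number one. We degenerate to a fibration whose base has exponentially large covering gonality, and we control the curves in its fibers by an argument over imperfect fields.
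\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to measure how far a complex Fano manifold $X$ of dimension $n$ can be from being rational, or from being fibered in simple curves. We use three invariants. The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$. The \emph{fibering genus} $\fg(X)$ and the \emph{fibering gonality} $\fgon(X)$ are the least genus and the least gonality of the general fiber of a rational fibration of $X$ in curves. Building on Koll\'ar's method \cite{Kol95}, Chen--Stapleton \cite{CS} and Chen--Church--Ji--Stapleton \cite{CCJS} proved that $\irr$ and $\fg$, respectively, are at least a constant times $\sqrt n$ on very general Fano hypersurfaces of small index. The latter authors asked for obstructions to fibrations of low gonality \cite[Question 1.1]{CCJS}.

For complete intersections whose degrees are very large compared to $n$, much more is true: measures of irrationality are comparable to the \emph{product} of the degrees. This was proposed by Bastianelli--De Poi--Ein--Lazarsfeld--Ullery \cite[Problem 4.1]{BDELU} and proved by Chen--Church--Zhao \cite{CCZ}. The proof bounds the gonality of all curves through a general point, so it cannot apply to Fano varieties, which are covered by rational curves. Our main result is that multiplicativity holds in the Fano range nonetheless.

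\begin{Lthm}\label{thm:A}
Let $X\subset\PP^N_\CC$ be a very general complete intersection of multidegree $(d_1,\dots,d_k)$. Choose positive integers $e_i<d_i/2$, put $\Delta=e_1\cdots e_k$, and assume that
\begin{equation}\label{eq:hyp}
N\ge\max\{100(k+7),\ 8\log_2\Delta\}.
\end{equation}
\begin{enumerate}
\item Every generically finite dominant rational map from $X$ to a ruled variety has degree at least $\Delta$. In particular, $\irr(X)\ge\Delta$.
\item If $\Delta>1$ is prime to $6$, then $\fg(X)>\Delta$ and $\fgon(X)\ge\sqrt\Delta$.
\end{enumerate}
\end{Lthm}

There is no upper bound on $N$. Condition \eqref{eq:hyp} is automatic if $X$ is Fano or Calabi--Yau and all $d_i>800$, and then
\[
\prod_{i=1}^k\left\lfloor\frac{d_i-1}{2}\right\rfloor\ \le\ \irr(X)\ \le\ \prod_{i=1}^k d_i .
\]
The table lists the bounds for $k$ equations of the same small degree $d$, with $N\ge100(k+7)$. All of these varieties are Fano.

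\begin{center}
\setlength{\tabcolsep}{10pt}\def\arraystretch{1.25}
\begin{tabular}{c|ccccc}
$d$ & 5 & 7 & 11 & 51 & 99\\ \hline
$\irr(X)\ge$ & $2^k$ & $3^k$ & $5^k$ & $25^k$ & $49^k$\\
$\fg(X)>$ & & & $5^k$ & $25^k$ & $49^k$\\
$\fgon(X)\ge$ & & & $5^{k/2}$ & $5^k$ & $7^k$
\end{tabular}
\end{center}

Since $k$ may be proportional to the dimension, we obtain exponential growth.

\begin{Lthm}\label{thm:B}
Let $n\ge800$ and $k=\lfloor n/100\rfloor-7$. There is a smooth Fano complete intersection $X$ of dimension $n$ with
\[
\irr(X)\ge49^k,\qquad \fg(X)>49^k,\qquad \fgon(X)\ge7^k .
\]
\end{Lthm}

A Fano complete intersection of dimension $n$ has degree at most $2^n$, so within this class only the base of the exponential can be improved. For Kummer covers the same proof determines the degree of irrationality exactly.

\begin{Lthm}\label{thm:C}
Let $N,d_i,e_i,\Delta$ be as in Theorem~\ref{thm:A}, and let $f_1,\dots,f_k$ be very general polynomials of degrees $d_1,\dots,d_k$ in $N$ variables. If $X$ has function field
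\[
\CC(x_1,\dots,x_N)\bigl(f_1^{1/e_1},\dots,f_k^{1/e_k}\bigr),
\]
then both conclusions of Theorem~\ref{thm:A} hold for $X$, and $\irr(X)=e_1\cdots e_k$. In particular, every positive integer is the degree of irrationality of a smooth Fano variety of Picard number one.
\end{Lthm}

Finally, at the price of an $\varepsilon$ in the exponent, multiplicativity holds with no relation at all between the degrees, the dimension and the codimension.

\begin{Lthm}\label{thm:D}
For every $\varepsilon>0$ there is a number $d_0=d_0(\varepsilon)$ such that a very general complex complete intersection $X$, of any positive dimension and any codimension, with all degrees at least $d_0$, satisfies
\[
\irr(X)\ge(\deg X)^{1-\varepsilon}.
\]
\end{Lthm}

\subsection{Comparison with earlier work}
The bounds of \cite{Kol95,CS} for maps from hypersurfaces to ruled varieties were recently sharpened by Fiammengo \cite{Fia}. In the Fano range they remain of order at most $\sqrt n$, and they require $d\gtrsim 2n/3$. The bounds on the fibering genus in \cite{CCJS} tend to infinity for Fano hypersurfaces only when $d/n\to1$. The case $k=1$ of Theorem~\ref{thm:A} gives $\fg(X)\ge d/2-3$ and $\fgon(X)\ge\sqrt{d/2-4}$ for very general Fano hypersurfaces with $d\ge11$ and $N\ge800$, which answers \cite[Question 1.1]{CCJS}. We know of no earlier computation of a value $\irr(X)>3$ for a rationally connected variety; see \cite{CM} for a survey.

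Stable irrationality is known in a much wider range. Schreieder \cite{Sch} proved it for very general hypersurfaces of logarithmic degree. Hotchkiss \cite{Hot} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} have now proved it in all dimensions for $d\ge5$ and $d=4$, respectively. For the degree of irrationality, these statements give $\irr(X)\ge2$.

On the general type side, multiplicative bounds go back to Lazarsfeld for curves \cite{Laz97} and to Chen for surfaces and in codimension two \cite{Chen}. The estimate of \cite[Theorem B]{CCZ} is asymptotically sharp for fixed $n$ and $k$. It needs all $d_i\ge n$, and it is nontrivial only when some $d_i>4(n+1)^2$. Theorem~\ref{thm:D} is weaker for fixed $n$ and $k$, but its threshold does not depend on them.

We have not optimized the constants in \eqref{eq:hyp}. Our method leaves the following open.

\begin{question}
Do $\irr(X)/\deg X$ and $\fgon(X)/\deg X$ tend to $1$ for very general Fano complete intersections of fixed codimension, as all the degrees tend to infinity?
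\end{question}

\subsection{Outline of the proof}
We apply Mori's degeneration \cite{Mori} to about $11N/12$ quadrics at once (Construction~\ref{con:deg}). This specializes $X$, in characteristic $0$, to a variety fibered over the intersection $B$ of the quadrics. Its generic fiber $V$ is a diagonal complete intersection of multidegree $(e_1,\dots,e_k)$ over $\CC(B)$. Fibrations in curves specialize along with $X$, and we obstruct them in two steps.

First, $B$ has covering gonality greater than $2^{N/8}$ (Corollary~\ref{cor:quadrics}). So the fibers of a fibration of smaller gonality are contracted in $B$, and they fiber $V$. Second, on the generic curve of any fibration of $V$ over $\CC(B)$, every divisor has degree divisible by $\Delta$ (Theorem~\ref{thm:index}). Here we follow Koll\'ar in reducing modulo the primes that divide $\Delta$. However, we use no global differential forms on the reduction. We measure instead the inseparability of the fields over which $V$ has a point, and each equation contributes its own factor.

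\section{Background}

The \emph{covering gonality} $\covgon(B)$ of a complex variety $B$ is the least gonality of the general member of a family of curves covering $B$. A curve dominated by a curve of gonality $\gamma$ has gonality at most $\gamma$, and a complex curve of genus $g$ has gonality at most $\lfloor(g+3)/2\rfloor$. A collection of polynomials is called \emph{generic} if its coefficients are algebraically independent over $\QQ$. Very general complex polynomials are generic, and we prove our theorems for generic equations.

The following notion lets us treat our three invariants together.

\begin{definition}
Let $E/K$ be a finitely generated field extension. A \emph{tower of type $(a,g)$} in $E/K$ is a chain $K\subset L\subset M\subset E$ such that $[E:M]=a$ and $M$ is the function field of a regular projective curve $C$ over $L$ with $H^0(C,\Oc_C)=L$ and $h^1(C,\Oc_C)=g$. The tower is \emph{split} if $C\cong\PP^1_L$.
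\end{definition}

For $E=\CC(X)$, a map of degree $a$ to a ruled variety gives a split tower of type $(a,0)$, and a fibration of genus $g$ gives a tower of type $(1,g)$. Gonality needs an extra step, because a pencil of minimal degree need not be defined over the base of the fibration. The argument is standard; compare \cite[\S2]{Poonen}.

\begin{lemma}\label{lem:gonal}
If $\fgon(X)=\gamma$, then $\CC(X)/\CC$ has a tower of type $(a,g)$ with $a\mid\gamma$ and $g\le(\gamma/a-1)^2$.
\end{lemma}

\begin{proof}
Let $C/L$ be the generic fiber of a fibration of gonality $\gamma$. Let $M'\subset\overline L(C)$ be generated over $\overline L$ by all functions of degree $\gamma$. This field is Galois stable, so $M'=M\overline L$ for some $L\subset M\subset L(C)$.

It suffices to show that a field $M_1$ generated by some of these functions has genus at most $(\delta-1)^2$, where $\delta$ is their common degree in $M_1$. This is clear for one function. If adjoining one more gives an extension of degree $b$, then Castelnuovo's inequality bounds the new genus by
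\[
b(\delta-1)^2+(b-1)(b\delta-1)\le(b\delta-1)^2. \qedhere
\]
\end{proof}

\subsection{Specialization of towers}
The next lemma combines the specialization arguments of \cite{CS} and \cite{CCJS}. We write $Ev$ for the residue field of a valuation $v$ on $E$.

\begin{lemma}\label{lem:spec}
Let $E/K$ be finitely generated of characteristic $0$. Let $v$ be a discrete valuation of $E$, nontrivial on $K$, with $\trdeg(Ev/Kv)=\trdeg(E/K)$. Given a tower $L\subset M$ of type $(a,g)$, let $L'$ be the algebraic closure of $Lv$ in $Mv$. Then $L'\subset Mv$ is a tower in $Ev/Kv$ of type $(a',g')$ with $a'\le a$ and $g'\le g$. It is split if the original tower is split.
\end{lemma}

\begin{proof}
Passing to residue fields cannot raise the transcendence degree of any step of the chain, so by hypothesis it preserves all of them. Also $[Ev:Mv]\le[E:M]$. Choose $f\in M$ whose residue is transcendental over $Lv$, and let $R$ be the valuation ring of $L$. It is excellent, as $L$ has characteristic $0$. Normalize the projective $f$-line over $R$ in $M$. Then $Mv$ is the function field of a component of the special fiber. By \cite[Proposition 3.4]{CCJS}, the normalization of a component of a normal degeneration has genus, over its field of constants, at most that of the generic fiber. The last assertion is the ruled residue theorem \cite{Ohm}.
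\end{proof}

\begin{corollary}\label{cor:spec}
Let $X$ be a complete intersection, or a Kummer cover as in Theorem~\ref{thm:C}, defined by generic polynomials over $\CC$. Let $\mathcal X\to\Aff^1_\CC$, with coordinate $\tau$, be smooth along an irreducible fiber $X_0$ at $\tau=0$. Suppose that the generic fiber is the affine variety of the same kind as $X$ defined by generic polynomials over $\CC(\tau)$ of the same degrees. If $\CC(X)/\CC$ has a tower of type $(a,g)$, then $\CC(X_0)/\CC$ has one of type $(a',g')$ with $a'\le a$ and $g'\le g$, which is split if the first is.
\end{corollary}

\begin{proof}
Some field isomorphism $\CC\cong\overline{\CC(\tau)}$ matches the two sets of coefficients. It carries the tower to the geometric generic fiber, and the result is defined over a finite extension $K$ of $\CC(\tau)$. Base change $\mathcal X$ to a valuation ring of $K$ lying over $\tau=0$. By smoothness, the local ring at the generic point of $X_0$ is a discrete valuation ring with residue field $\CC(X_0)$. Now apply Lemma~\ref{lem:spec}.
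\end{proof}

\section{Covering gonality of complete intersections of large codimension}

This section treats the base of our degeneration. We need a bound that is meaningful for equations of degree two in high dimension.

\begin{theorem}\label{thm:covgon}
Let $B\subset\PP^N_\CC$ be a smooth complete intersection of $r$ hypersurfaces of degree $w$, of dimension $m=N-r\ge1$. Then $\gamma=\covgon(B)$ satisfies
\[
wr\ \le\ 5m+\sum_{j=1}^N\min\{w,\gamma^{1/j}\}.
\]
\end{theorem}

As in \cite{CCZ}, we separate points by cutting down log canonical centers, following Angehrn--Siu \cite{AS}. We do this in $\PP^N$, where the equations of $B$ cut any center that is not contained in $B$. To keep the total cost linear in $N$, we use Helmke's local discrepancy \cite{Hel} and a multiplicity estimate due to Han.

Say that a variety $Z$ is \emph{of klt type} at $x$ if $(Z,\Theta)$ is klt near $x$ for some effective $\QQ$-divisor $\Theta$. Then $Z$ is normal and Cohen--Macaulay at $x$. The next lemma is a weak form of Han's bound \cite{Han}. We include a short proof, whose last step is his.

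\begin{lemma}\label{lem:mult}
Suppose that $Z$ has dimension $j\ge1$, is of klt type at $x$, and has embedding dimension at most $m$ there. Then $\mu=\mult_xZ$ is at most $(6m/j)^{j/2}$.
\end{lemma}

\begin{proof}
We may assume $j<m$ and work with an analytic germ in $(\CC^m,0)$. A general linear projection $\pi\colon(Z,x)\to(\CC^j,0)$ is finite and flat of degree $\mu$, and $\m_x$ is integral over $\m_0\Oc_Z$. By Nakayama's lemma, $\Oc_{Z,x}$ has a basis over $\Oc_{\CC^j,0}$ consisting of distinct monomials $\beta_1,\dots,\beta_\mu$ in the other $m-j$ coordinates. Let $n_1,\dots,n_\mu$ be their degrees.

Let $G_s$ be the prime divisors over $Z$ that lie over the exceptional divisor of the blow-up of $0\in\CC^j$. Their ramification indices $\rho_s$ and residue degrees $\phi_s$ satisfy $\sum\rho_s\phi_s=\mu$, and $\ord_{G_s}(\m_x)=\rho_s$. Hence $\operatorname{Tr}(\beta_a\beta_b)$ vanishes to order at least $n_a+n_b$ at $0$. If $R$ is the ramification divisor of $\pi$, then $\pi_*R$ is defined by $\det(\operatorname{Tr}(\beta_a\beta_b))$, so
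\[
\mult_0\pi_*R\ge2\sum_a n_a .
\]
On the other hand, $K_Z+\Theta=\pi^*K_{\CC^j}+R+\Theta$. Thus $R+\Theta$ is $\QQ$-Cartier, and the log discrepancy of $G_s$ for $(Z,\Theta)$ is $j\rho_s-\ord_{G_s}(R+\Theta)$, which is positive. Taking the norm of an equation for a multiple of $R+\Theta$ gives
\[
\mult_0\pi_*(R+\Theta)=\sum_s\phi_s\ord_{G_s}(R+\Theta)\le j\mu .
\]
So the mean of the $n_a$ is at most $j/2$. For $0<\zeta<1$, the inequality of arithmetic and geometric means gives $\mu\zeta^{j/2}\le\sum_a\zeta^{n_a}\le(1-\zeta)^{j-m}$. With $\zeta=j/(2m-j)$ we get
\[
\mu\le\Bigl(\frac{2m}{j}\Bigr)^{j/2}\Bigl(1+\frac{j}{2(m-j)}\Bigr)^{m-j}\le\Bigl(\frac{6m}{j}\Bigr)^{j/2}. \qedhere
\]
\end{proof}

A \emph{$\QQ$-ideal} on $\PP^N$ is a formal product $\df=\prod\af_i^{b_i}$ of nonzero ideal sheaves with rational exponents $b_i\ge0$. It has \emph{degree at most $\sum b_il_i$} if each $\af_i(l_i)$ is globally generated. Replacing each $\af_i$ by an average of many general members of $\af_i(l_i)$, we may use the usual theory of pairs. In particular, near a point $x$ where $\df$ is log canonical (lc), an intersection of lc centers is a union of lc centers \cite{Kaw}. So if $\df$ is not klt at $x$, there is a unique minimal lc center through $x$, and it is of klt type at $x$ \cite[Theorem 7.2]{FG}. If $\df$ is klt at $x$, we take the minimal center to be $\PP^N$. For $\df$ lc at $x$, put
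\[
\theta_x(\df)=\max\{\theta\ge0:\ \df\cdot\m_x^\theta\text{ is lc at }x\}.
\]

\begin{lemma}\label{lem:theta}
Let $\df$ be lc at $x$, with minimal center $Z$.
\begin{enumerate}
\item $\theta_x(\df)\le\dim Z$.
\item If $\af\subset\m_x^c+I_Z$ and $\df\cdot\af^b$ is lc at $x$, then $\theta_x(\df\cdot\af^b)\le\theta_x(\df)-bc$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are clear if $Z=\PP^N$, so assume otherwise.

(1) Suppose that $\theta=\theta_x(\df)>j=\dim Z$. For general hyperplanes $H_1,\dots,H_j$ through $x$, put $\df'=\df\cdot I_{H_1}\cdots I_{H_j}$. By Bertini's theorem on a log resolution, $\df'\cdot\m_x^{\theta-j}$ is lc at $x$. But $x$ is an isolated point of $Z\cap H_1\cap\dots\cap H_j$, hence an lc center of $\df'$. This is a contradiction.

(2) Put $\theta'=\theta_x(\df\cdot\af^b)$. Then $\df\cdot(\m_x^c+I_Z)^b\cdot\m_x^{\theta'}$ is lc at $x$, so its power $1-\eta$ is klt at $x$ for small $\eta>0$. We use the summation formula for multiplier ideals \cite{Tak,JM}, which states that
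\[
\mathcal J\bigl((\af_1+\af_2)^b\cdot\mathfrak c\bigr)=\sum_{b_1+b_2=b}\mathcal J\bigl(\af_1^{b_1}\af_2^{b_2}\cdot\mathfrak c\bigr)
\]
for a $\QQ$-ideal $\mathfrak c$. If the left side is trivial at $x$, so is one summand. Hence for some $\beta\in[0,b]$, depending on $\eta$, the power $1-\eta$ of
\[
\df\cdot\m_x^{c(b-\beta)+\theta'}\cdot I_Z^{\beta}
\]
is klt at $x$. Let $\eta\to0$ and pass to a limit point $\beta$. For this $\beta$ the displayed product is lc at $x$. As $Z$ is an lc center of $\df$, this forces $\beta=0$. So $\theta_x(\df)\ge bc+\theta'$.
\end{proof}

\begin{proposition}\label{prop:separate}
Let $\Gamma\subset\PP^N$ be finite and nonempty, and let $\lambda_1\ge\dots\ge\lambda_N>0$. Assume the following.
\begin{itemize}
\item[$(*)$] Let $Z$ be a subvariety of dimension $j\ge1$, let $S\subset\Gamma\cap Z$ be a nonempty set of points at which $Z$ is of klt type, and let $\epsilon>0$. Then there are positive integers $l,c$ with $l\le(\lambda_j+\epsilon)c$ and a form of degree $l$, not identically zero on $Z$, that lies in $\m_x^c+I_Z$ for all $x\in S$.
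\end{itemize}
If $\alpha$ is an integer with $\alpha+N+1>\sum_j\lambda_j$, then some form of degree $\alpha$ is nonzero at exactly one point of $\Gamma$.
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$. Consider triples $(\df,S,Z)$ with $\emptyset\ne S\subset\Gamma$, such that $\df$ is lc with minimal center $Z$ at each point of $S$ and is not lc at any point of $\Gamma\setminus S$. We start with $(\Oc,\Gamma,\PP^N)$. Given a triple with $j=\dim Z\ge1$, we construct one with a smaller center.

Take a form $s$ and integers $l,c$ from $(*)$. After replacing $s$ by a power, $I_Z(l)$ is globally generated, and so is $\af(l)$ for $\af=(s)+I_Z$. For $x\in S$, let $b_x$ be the largest number such that $\df\cdot\af^{b_x}$ is lc at $x$. Let $b=\max_{x\in S} b_x$, and let $S_1$ be the set where the maximum is attained. Then $\df\cdot\af^b$ is lc at the points of $S_1$ and at no other point of $\Gamma$. Through each $x\in S_1$ it has an lc center inside the zero set of $\af$. So its minimal center $Z_x$ at $x$ is a proper subvariety of $Z$.

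Let $Z'$ be one of the $Z_x$ of largest dimension, and put $S'=\{x\in S_1:Z_x=Z'\}$. If $x\in S_1\setminus S'$, then $Z_x$ misses $S'$. Indeed, otherwise $Z_x\supset Z'$ by minimality, and so $Z_x=Z'$. Choose a form $h$ that vanishes on all these $Z_x$ and at no point of $S'$. For $\df'=\df\cdot\af^b\cdot(h)^\eta$, with $\eta>0$ arbitrarily small, $(\df',S',Z')$ is the required triple. Apart from the contribution of $h$, the degree has increased by at most $bl$. By Lemma~\ref{lem:theta}, for each $x\in S'$,
\[
bl\le(\lambda_j+\epsilon)\bigl(\theta_x(\df)-\theta_x(\df')\bigr)\le\int_{\theta_x(\df')}^{\theta_x(\df)}\bigl(\lambda_{\lceil\theta\rceil}+\epsilon\bigr)\,d\theta .
\]

The process ends with a triple $(\df,\{x\},\{x\})$. The point $x$ belongs to $S$ at every stage, so the integrals add up to $\sum\lambda_j+N\epsilon$. Thus we can arrange that $\df$ has degree less than $\alpha+N+1$.

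For small $\eta>0$, put $\theta=\theta_x(\df^{1-\eta})$. It tends to $0$ with $\eta$, since $\{x\}$ is an lc center of $\df$. So $\df^{1-\eta}\cdot\m_x^\theta$ still has degree less than $\alpha+N+1$. The zero scheme of its multiplier ideal $\mathcal J$ contains $\Gamma$ and has $x$ as an isolated point. By Nadel vanishing, $H^1(\PP^N,\mathcal J(\alpha))=0$. Hence some form of degree $\alpha$ is nonzero at $x$ and vanishes on the rest of this scheme.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covgon}]
The integral curves of degree less than $\gamma$ in $B$ form a bounded family and have gonality less than $\gamma$. So they lie in a proper closed subset $\Sigma\subset B$. Taking general linear sections, we see that every positive-dimensional subvariety of $B$ not contained in $\Sigma$ has degree at least $\gamma$.

Put $\alpha=wr-N-1$, so that $K_B=\Oc_B(\alpha)$. As in \cite[\S1]{BDELU}, choose a smooth family of curves of gonality $\gamma$ with a generically finite dominant map $f\colon\mathcal C\to B$, such that a general member $C$ maps birationally onto its image. Then $K_C=f^*K_B|_C+R|_C$, where $R$ is the ramification divisor of $f$. A general fiber of a map $C\to\PP^1$ of degree $\gamma$ avoids $R$, and it maps bijectively onto a set $\Gamma\subset B\setminus\Sigma$ of $\gamma$ points. No form of degree $\alpha$ is nonzero at exactly one point of $\Gamma$: such a form would give a regular $1$-form on $C$ with nonzero trace on $\PP^1$.

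Put $\nu_j=\sqrt{6m/j}$ for $j\le m$ and $\nu_j=0$ for $j>m$. We check $(*)$ for
\[
\lambda_j=\min\{w,\gamma^{1/j}\}+\nu_j .
\]
Forms of degree $l$ restrict to a space of dimension asymptotic to $(\deg Z)\,l^j/j!$ on $Z$. Vanishing to order $c$ on $Z$ at $x$ imposes asymptotically at most $(\mult_xZ)\,c^j/j!$ conditions. So the required form exists with $l/c$ arbitrarily close to
\begin{equation}\label{eq:ratio}
\Bigl(\frac{1}{\deg Z}\sum_{x\in S}\mult_xZ\Bigr)^{1/j}.
\end{equation}
This number is always at most $\gamma^{1/j}$. If $Z\not\subset B$, we may instead use an equation of $B$, with $l=w$ and $c=1$. If $Z\subset B$, then $\deg Z\ge\gamma\ge|S|$, and Lemma~\ref{lem:mult} bounds \eqref{eq:ratio} by $\nu_j$. So $(*)$ holds, and Proposition~\ref{prop:separate} gives $wr\le\sum\lambda_j$. Finally, $\sum\nu_j\le2\sqrt6\,m\le5m$.
\end{proof}

\begin{corollary}\label{cor:quadrics}
A smooth complete intersection of quadrics $B\subset\PP^N_\CC$ of dimension $1\le m\le N/12$ has $\covgon(B)>2^{N/8}$.
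\end{corollary}

\begin{proof}
Suppose not. Since $2^s\le1+s$ for $0\le s\le1$, Theorem~\ref{thm:covgon} gives
\[
2N-7m\le\int_0^N\min\{2,2^{N/(8u)}\}\,du\le\frac N4+\int_{N/8}^N\Bigl(1+\frac{N}{8u}\Bigr)du=\frac{9+\ln8}{8}N<1.39N .
\]
But $2N-7m\ge17N/12>1.41N$.
\end{proof}

\section{Closed points on diagonal complete intersections}

We turn to the fiber of the degeneration. The following data are fixed in this section and the next.

\begin{notation}\label{not:model}
Let $e_1,\dots,e_k$ be positive integers with product $\Delta$, and let $N\ge100(k+7)$. Put $m=\lfloor N/12\rfloor$ and $r=N-m$, and let $t$ be either $r-k$ or $r$. Choose polynomials $Q_1,\dots,Q_r$ of degree $2$ and linear forms $a_{ij}$ in $\CC[x_1,\dots,x_N]$, for $1\le i\le k$ and $0\le j\le t$, which together are generic. Let $B\subset\PP^N$ be the smooth complete intersection defined by the $Q_l$, and put $F=\CC(B)$. Define $V\subset\PP^{t+k}_F$ by
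\begin{equation}\label{eq:V}
z_i^{e_i}=\sum_{j=0}^ta_{ij}(x)\,y_j^{e_i}\qquad(1\le i\le k).
\end{equation}
Let $X_0\subset\Aff^{N+t+k}$ be defined by $Q_1=\dots=Q_r=0$ and \eqref{eq:V} with $y_0=1$.

By Bertini's theorem, the right sides of \eqref{eq:V} define a simple normal crossing divisor in $\PP^t_F$. So $V$ is a smooth, geometrically integral complete intersection. As $X_0$ is finite and flat over $(B\cap\Aff^N)\times\Aff^t$, it is integral. We put $E=F(V)=\CC(X_0)$.
\end{notation}

\begin{theorem}\label{thm:index}
Let $F\subset M\subset E$ be an intermediate field. Assume that either
\begin{enumerate}
\item $\trdeg(E/M)\ge1$, or
\item $\Delta$ is prime to $6$, and there is a tower $F\subset L\subset M\subset E$ of type $(a,1)$.
\end{enumerate}
Then $\Delta$ divides the degree of every finite extension $M'/M$ with $V(M')\ne\emptyset$.
\end{theorem}

Part (1) is an incompressibility statement. For a single equation of prime degree, its characteristic $p$ counterpart is close in spirit to the results of Totaro \cite{Tot} and Scully \cite{Scu} on quasilinear hypersurfaces. The difficulty here is that there are far more coefficients $a_{ij}$ than the transcendence degree $m$ of $F$, so their differentials cannot be independent. We use their second derivatives instead.

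\subsection{A model in characteristic $p$}
Fix a prime $p\mid\Delta$. Put $\FF=\overline{\FF}_p$ and $F_0=\FF(u_1,\dots,u_m)$, and let $h=\lfloor m/2\rfloor$. Our assumption on $N$ gives
\[
h-2k\ge\frac{N}{24}-1-\Bigl(\frac{N}{50}-14\Bigr)=\frac{13N}{600}+13\ge\sqrt N .
\]
The $h\times h$ matrices of rank at most $2k$ have codimension $(h-2k)^2\ge r$. So there is an $r$-dimensional space of matrices over $\FF$ whose nonzero members, over any extension field, have rank greater than $2k$. View a basis of it as bilinear forms $b_1,\dots,b_r$ in the variables $(U_1,\dots,U_h)$ and $(U_{h+1},\dots,U_{2h})$, and put
\[
\varphi(U)=\bigl(U_1,\dots,U_m,b_1(U),\dots,b_r(U)\bigr)\in\Aff^N .
\]

Let $\Omega$ be any algebraically closed field containing $F_0$. Let $W\subset\Omega[U]$ be the vector space with basis $1,U_1,\dots,U_m,b_1,\dots,b_r$. We compute in the local ring
\[
\Lambda=\Omega[U]/\bigl((U_1-u_1)^p,\dots,(U_m-u_m)^p\bigr),
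\]
with maximal ideal $\n$. For a field $F_0^p\subset D\subset\Omega$, let $J_D\subset\n$ be the ideal generated by the polynomials in $D[U]$ that vanish at $u$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $f\in W$ is equal in $\Lambda$ to a sum of at most $2k$ products of two elements of $\n$, then $f=0$.
\item If $[D(u):D]=p^{m-c}$, then $J_D$ is generated by $c$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The derivations $\partial/\partial U_j$ act on $\Lambda$. By the product rule, $f$ and its gradient vanish at $u$, and its Hessian at $u$ has rank at most $4k$. The rank of the Hessian is twice the rank of the bilinear part of $f$. So that part is zero, and then $f=0$.

(2) Renumber so that $u_{c+1},\dots,u_m$ is a $p$-basis of $D(u)/D$, and write $u_j=P_j(u_{c+1},\dots,u_m)$ for $j\le c$, with $P_j$ a polynomial over $D$. The kernel of $D[U]\to D(u)$ is generated by the $U_j-P_j$ for $j\le c$ and the $U_j^p-u_j^p$ for $j>c$. The latter vanish in $\Lambda$.
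\end{proof}

Given linear forms $\bar a_{ij}$ in $x_1,\dots,x_N$ over $\FF$ and a vector $y=(y_0,\dots,y_t)$, define linear forms $A_i(y)=\sum_j y_j^{e_i}\bar a_{ij}$.

\begin{lemma}\label{lem:general}
A general choice of the $\bar a_{ij}$ has the following properties over every extension field of $\FF$.
\begin{enumerate}
\item For every $y\ne0$, the forms $A_1(y),\dots,A_k(y)$ are linearly independent.
\item Let $y=(1,y_1,\dots,y_t)$, with the $y_j$ algebraically independent over $F_0$. For all but finitely many $y'=(1,y'_1,\dots,y'_t)$, the $2k$ forms $A_i(y),A_i(y')$ are linearly independent.
\item For $y$ as in (2), the polynomials $A_i(y)\circ\varphi$ have linearly independent gradients at $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $y\ne0$, the tuple $(A_i(y))_i$ is a surjective linear function of the $\bar a_{ij}$. Dependent tuples have codimension $N-k+1>t$. Since $[y]$ varies in $\PP^t$, this proves (1).

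For (2), consider the pairs $(y,y')\in\Aff^t\times\Aff^t$ such that $(y_j^{e_i})_j\ne({y'_j}^{e_i})_j$ for every $i$. Given $y$, this excludes finitely many $y'$. For such a pair, $(A_i(y),A_i(y'))_i$ is a surjective linear function of the $\bar a_{ij}$. Dependent tuples now have codimension $N-2k+1$, which exceeds $t$ because $m\ge2k$. So for general $\bar a_{ij}$, the pairs giving dependent tuples form a locus of dimension less than $t$. It does not dominate the first factor.

Condition (3) is open, and it holds when $A_i(y)=y_0^{e_i}x_i$.
\end{proof}

Fix such $\bar a_{ij}$. For a point $(y,z)$ with coordinates in $\Omega$, put
\[
\ell_i=A_i(y)\circ\varphi-z_i^{e_i}\in W .
\]
Let $V_0\subset\PP^{t+k}_{F_0}$ be defined by $\ell_1(u)=\dots=\ell_k(u)=0$. Every point of $V_0$ has $y\ne0$. With $y_0=1$, the same equations define a finite flat cover $Y_0$ of the affine space over $\FF$ with coordinates $(u,y_1,\dots,y_t)$. By Lemma~\ref{lem:general}(3), they satisfy the Jacobian criterion at the generic points of $Y_0$. Let $E_0$ be the function field of one component of $Y_0$.

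\begin{proposition}\label{prop:separable}
If $F_0\subset L\subset E_0$ and $\trdeg(E_0/L)\ge1$, then $L$ is separable over $F_0$.
\end{proposition}

\begin{proof}
Take $\Omega=\overline{E_0}$, and let $(y,z)\in V_0(E_0)$ be the tautological point. Put $I=\{i:p\mid e_i\}$. The module of differentials of $E_0/\FF$ is generated by the $du_j,dy_j,dz_i$, with one relation for each equation. For $i\notin I$, the relation eliminates $dz_i$. For $i\in I$, it reads $\sum_j(\partial\ell_i/\partial U_j)(u)\,du_j=0$, and these relations are independent. So the $du_j$ span a space of dimension $m-|I|$. Equivalently, $[E_0^p(u):E_0^p]=p^{m-|I|}$.

By Lemma~\ref{lem:local}(2), the ideal $J_{E_0^p}$ has $|I|$ generators. It contains the $\ell_i$ with $i\in I$, and these are independent modulo $\n^2$. By Nakayama's lemma, they generate it.

Suppose that $L/F_0$ is not separable. Then $u_1,\dots,u_m$ are $p$-dependent in $L$. Thus $P(u)=0$ for some nonzero $P\in L^p[U]$ of degree less than $p$ in each variable. If we choose $P$ of least total degree, its gradient at $u$ is nonzero. In $\Lambda$ we can write
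\[
P=\sum_{i\in I}(c_i+\xi_i)\ell_i,\qquad c_i\in\Omega,\quad \xi_i\in\n,
\]
and the $c_i$ are not all zero.

The field $E_0$ is algebraic over $F_0(y)$ but not over $L$. Hence $y$ has infinitely many images under $\operatorname{Aut}(\Omega/L)$. By Lemma~\ref{lem:general}(2), we can choose $\sigma$ in this group such that the $2k$ polynomials $\ell_i,\sigma\ell_i$ are linearly independent. Since $\sigma$ fixes $u$, it acts on $\Lambda$ through the coefficients, and it fixes $P$. Therefore
\[
\sum_{i\in I}c_i\ell_i-\sum_{i\in I}\sigma(c_i)\,\sigma\ell_i=\sum_{i\in I}\sigma(\xi_i)\,\sigma\ell_i-\sum_{i\in I}\xi_i\ell_i
\]
in $\Lambda$. The left side is a nonzero element of $W$. The right side is a sum of at most $2k$ products of two elements of $\n$. This contradicts Lemma~\ref{lem:local}(1).
\end{proof}

\begin{proposition}\label{prop:divisible}
Let $M/F_0$ be a separable extension, and let $M'/M$ be a finite extension with $V_0(M')\ne\emptyset$. Then the $p$-part $\Delta_p$ of $\Delta$ divides $[M':M]$.
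\end{proposition}

\begin{proof}
Take $\Omega=\overline{M'}$ and a point $(y,z)\in V_0(M')$. Let $q=p^\nu$ be the largest power of $p$ that divides some $e_i$. For $1\le s\le\nu$, let $k_s$ be the number of $i$ with $p^s\mid e_i$. Then $\Delta_p=p^{k_1+\dots+k_\nu}$.

Fix $s$, put $D={M'}^{p^s}F_0^p$, and write $[D(u):D]=p^{m-c}$. The $k_s$ polynomials $\ell_i$ with $p^s\mid e_i$ have coefficients in $D$, so they lie in $J_D$. They are linearly independent by Lemma~\ref{lem:general}(1). If $c<k_s$, then by Lemma~\ref{lem:local}(2) a nonzero linear combination of them lies in $\n J_D$. It is then a sum of $c$ products of two elements of $\n$, contrary to Lemma~\ref{lem:local}(1). So $c\ge k_s$. Raising the extension $D(u)/D$ to the power $p^{\nu-s}$, we find that
\[
\bigl[{M'}^qF_0^{p^{\nu-s}}:{M'}^qF_0^{p^{\nu-s+1}}\bigr]\quad\text{divides}\quad p^{m-k_s}.
\]
Multiplying over $s$ shows that $[{M'}^qF_0:{M'}^q]$ divides $q^m/\Delta_p$.

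Since $M/F_0$ is separable, $M^q$ and $F_0$ are linearly disjoint over $F_0^q$. So $[M^qF_0:M^q]=q^m$. This number divides
\[
[{M'}^qF_0:M^q]=[{M'}^qF_0:{M'}^q]\cdot[M':M],
\]
and the proposition follows.
\end{proof}

\subsection{Lifting to characteristic zero}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Fix a prime $p\mid\Delta$. We show that $\Delta_p$ divides $[M':M]$. Lift the coefficients of the quadratic polynomials $x_{m+l}-b_l(x_1,\dots,x_m)$ and of the linear forms $\bar a_{ij}$, including the zero coefficients, to the ring of integers of the maximal unramified extension $\QQ_p^{\mathrm{ur}}$. Residue classes are uncountable, so the lifts can be taken algebraically independent over $\QQ$. Hence there is an isomorphism $\CC\cong\overline{\QQ}_p$ under which the $Q_l$ and the $a_{ij}$ become these lifts.

The fields $M$ and $M'$, the point of $V(M')$, and the tower in case (2) are all defined over a finite extension $K$ of $\QQ_p^{\mathrm{ur}}$. We work over $K$ and keep the same names. Over the ring of integers of $K$, the equations of $X_0$ define a scheme with special fiber $Y_0$, and it is smooth at the generic points of $Y_0$. This gives a discrete valuation $v$ on $E$ with $Ev=E_0$, under which $x$ has residue $\varphi(u)$. In particular $F_0\subset Fv$.

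We claim that $Mv$ is separable over $F_0$. In case (1) we have $\trdeg(E_0/Mv)\ge1$, so this is Proposition~\ref{prop:separable}. In case (2), Lemma~\ref{lem:spec} shows that $Mv$ is the function field of a regular curve of genus at most $1$ over its field of constants $L'\supset F_0$. By Tate's genus change formula in the form \cite[Theorem 2.8]{CCJS}, a regular curve of genus $g$ is smooth over its field of constants if $p\ge2g+3$. Here $p\ge5$, so $Mv/L'$ is separable. So is $L'/F_0$, by Proposition~\ref{prop:separable}. This proves the claim.

Let $v'$ be any extension of $v|_M$ to $M'$. The point of $V(M')$ reduces to a point of $V_0(M'v')$. By Proposition~\ref{prop:divisible}, the residue degree $[M'v':Mv]$ is divisible by $\Delta_p$. Since $v$ is discrete and $M'/M$ is separable, $[M':M]$ is the sum over all $v'$ of the residue degree times the ramification index. So $\Delta_p$ divides $[M':M]$.
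\end{proof}

\section{Lower bounds for Fano complete intersections and Kummer covers}

We now combine the two preceding sections. Theorems~\ref{thm:A} and~\ref{thm:C} will both follow from Theorem~\ref{thm:towers}.

\begin{construction}\label{con:deg}
Keep Notation~\ref{not:model}, and let $d_i>2e_i$. Choose polynomials $G_i(x)$ of degree $d_i$ such that the $Q_l$, $a_{ij}$ and $G_i$ together are generic. Let $\omega_1,\dots,\omega_r$ be the first $r$ of the variables $y_1,\dots,y_t,z_1,\dots,z_k$. With $y_0=1$, define $\mathcal X\subset\Aff^{N+t+k}\times\Aff^1$ by
\[
Q_l(x)=\tau\omega_l\quad(1\le l\le r),\qquad
z_i^{e_i}=\sum_{j=0}^ta_{ij}(x)\,y_j^{e_i}+\tau G_i(x)\quad(1\le i\le k).
\]
The fiber at $\tau=0$ is $X_0$. It is integral of the expected dimension, so after we remove its singular locus, $\mathcal X\to\Aff^1$ is smooth along it.

Over $\CC(\tau)$ we substitute $\omega_l=Q_l/\tau$. Each term $a_{ij}y_j^{e_i}$ becomes a polynomial in $x$ of degree at most $2e_i+1\le d_i$. There are two cases.
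\begin{enumerate}
\item If $t=r-k$, the $z_i$ are eliminated as well. The generic fiber is a complete intersection of multidegree $(d_1,\dots,d_k)$ in $\Aff^N$.
\item If $t=r$, the generic fiber is a cover $z_i^{e_i}=f_i(x)$ of $\Aff^N$ with $\deg f_i=d_i$.
\end{enumerate}
In both cases the defining polynomials are generic, because of the terms $\tau G_i$.
\end{construction}

\begin{theorem}\label{thm:towers}
Let $X$ be as in Theorem~\ref{thm:A} or Theorem~\ref{thm:C}. Suppose that $\CC(X)/\CC$ has a tower of type $(a,g)$ with $a\lfloor(g+3)/2\rfloor\le2^{N/8}$.
\begin{enumerate}
\item If the tower is split, then $a\ge\Delta$.
\item If $\Delta$ is prime to $6$, then $a\cdot\max\{1,g-1\}\ge\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Corollary~\ref{cor:spec} and Construction~\ref{con:deg} give a tower $\CC\subset L\subset M\subset E$ of type $(a',g')$ with $a'\le a$ and $g'\le g$, split if the first one is. Replace $L$ by its algebraic closure in $E$, and $M$ by its compositum with this field. As the characteristic is $0$, this preserves $g'$ and splitness, and it can only lower $a'$. Now $E/M$ corresponds to a map $C\to C'$ of degree $a'$ between smooth, projective, geometrically connected curves over $L$.

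By Corollary~\ref{cor:quadrics}, the gonality of $C_{\overline L}$ is at most
\[
a'\lfloor(g'+3)/2\rfloor\le2^{N/8}<\covgon(B).
\]
The curve $C$ is the generic fiber of a rational fibration of $X_0$. If the dominant map $X_0\to B$ did not contract its fibers, their images would cover $B$ by curves of gonality less than $\covgon(B)$. So every function in $F$ is constant on $C$; that is, $F\subset L$.

The equality $L(C)=F(V)$ gives a rational map $C\dashrightarrow V$ over $F$. It is a morphism, because $V$ is projective. Thus $V$ has a point over the residue field of every closed point of $C$. By Theorem~\ref{thm:index}(1), applied to $L$, every divisor on $C$ has degree divisible by $\Delta$.

If the tower is split, we pull back an $L$-point of $C'$ and get $\Delta\mid a'$. This proves (1). Now let $\Delta$ be prime to $6$. Pulling back a canonical divisor of $C'$ gives $\Delta\mid a'(g'-1)$, which proves (2) when $g'\ne1$. When $g'=1$, we apply Theorem~\ref{thm:index}(2) with $M'=E$ and get $\Delta\mid a'$.
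\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
Recall that $\Delta\le2^{N/8}$. A map of degree $a<\Delta$ to a ruled variety would contradict Theorem~\ref{thm:towers}(1).

Let $\Delta>1$ be prime to $6$, so that $\Delta\ge5$. A fibration of genus $g\le\Delta$ has $\lfloor(g+3)/2\rfloor\le\Delta$ and $\max\{1,g-1\}<\Delta$, contrary to Theorem~\ref{thm:towers}(2). Next suppose that $\gamma=\fgon(X)$ satisfies $\gamma^2<\Delta$. Lemma~\ref{lem:gonal} gives a tower with
\[
a(g+1)\le a(\gamma/a)^2<\Delta .
\]
Both $\lfloor(g+3)/2\rfloor$ and $\max\{1,g-1\}$ are at most $g+1$, so this again contradicts Theorem~\ref{thm:towers}(2).

For a Kummer cover, the covering map has degree $\Delta$, so $\irr(X)=\Delta$. Finally, given $e\ge2$, take $k=1$, $d_1=3e$ and $N\ge\max\{800,3e\}$. Then \eqref{eq:hyp} holds. The cyclic cover $X\to\PP^N$ of degree $e$ branched along a very general hypersurface of degree $3e$ is smooth, and $-K_X$ is the pullback of the ample line bundle $\Oc(N+1-3(e-1))$. It has Picard number one, by the Lefschetz theorem applied to the reduced ramification divisor, and $\irr(X)=e$. For $e=1$ take $\PP^N$.
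\end{proof}

\section{Bounds in terms of the dimension or the degree alone}

It remains to choose the parameters. For the bound in terms of the dimension, we use many equations of a fixed degree.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $k$ very general equations of degree $99$ in $\PP^N$, where $N=n+k$, and put $e_i=49$. Then $N\ge100(k+7)$, so $X$ is Fano. Also $8\log_2\Delta\le48k\le N$. Theorem~\ref{thm:A} now applies with $\Delta=49^k$.
\end{proof}

For the bound in terms of the degree, we must also treat the range where \eqref{eq:hyp} fails. There we iterate Mori's degeneration to replace each equation by several equations of a fixed degree $w$, and we apply Theorem~\ref{thm:covgon} directly.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
We may assume $\varepsilon<1$. Put $\eta=\varepsilon/2$, and fix an integer $w\ge2$ so large that
\begin{equation}\label{eq:w}
\frac{80\log_2w}{w}+\frac{1+16\log_2w}{w^{\eta/2}}<\frac\eta2 .
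\end{equation}
Set $d_0=\max\{2^{100},w^{1/\eta}\}$. Let $X\subset\PP^N$ have dimension $n$ and degrees $d_1,\dots,d_k\ge d_0$, and put $D=\deg X$.

If $N\ge8\log_2D$, then $N\ge800k$, so \eqref{eq:hyp} holds with $e_i=\lfloor(d_i-1)/2\rfloor$. As $e_i\ge d_i/4\ge d_i^{1-\varepsilon}$, we are done by Theorem~\ref{thm:A}.

Now let $N<8\log_2D$. Put $r_i=\lfloor\log_wd_i\rfloor$ and $r=\sum r_i$. Since $w^{r_i}\ge d_i/w\ge d_i^{1-\eta}$, we have
\[
w^r\ge D^{1-\eta}\qquad\text{and}\qquad n\le16\,r\log_2w .
\]
Choose polynomials $h_{ij}(x)$ of degree $w$ and $G_i(x)$ of degree $d_i$ which together are generic. Introduce variables $y_{ij}$ for $1\le j<r_i$, and set $y_{i0}=0$ and $y_{ir_i}=G_i(x)$. Consider the family
\[
y_{i,j-1}^w+h_{ij}(x)=\tau y_{ij}\qquad(1\le i\le k,\ 1\le j\le r_i).
\]
Over $\CC(\tau)$ we can eliminate the new variables successively. What remains are $k$ equations, which equate $G_i$ with a polynomial of degree at most $w^{r_i}\le d_i$ not involving the $G$'s. So the generic fiber is a generic complete intersection of multidegree $(d_1,\dots,d_k)$.

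The special fiber is the affine part of a complete intersection $B'\subset\PP^{n+r}$ of $r$ hypersurfaces of degree $w$. It is smooth, since it is a fiber product of cyclic covers of $\{h_{11}=\dots=h_{k1}=0\}$ whose branch divisors have simple normal crossings. By Corollary~\ref{cor:spec}, $B'$ has a map of degree at most $\irr(X)$ to a ruled variety. Hence $\irr(X)\ge\gamma$, where $\gamma=\covgon(B')$.

Suppose that $\gamma<w^{(1-\eta)r}$. For $j>(1-\eta/2)r$ we then have $\gamma^{1/j}\le w^{1-\eta/2}$. Theorem~\ref{thm:covgon} gives
\[
wr\le5n+(1-\eta/2)\,rw+(n+r)\,w^{1-\eta/2}.
\]
Dividing by $wr$ contradicts \eqref{eq:w}. Therefore $\irr(X)\ge w^{(1-\eta)r}\ge D^{(1-\eta)^2}\ge D^{1-\varepsilon}$.
\end{proof}

\end{document}
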